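\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{lemma}[proposition]{Lemma}

\def\pf{\noindent{\textit{Proof:} }}
\def\qed{\hfill{q.e.d.}\medskip}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\Hy}{\mathbb{H}^{n+1}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\mvr}{m_{\rm VR}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Volume and quasi-local mass]{A monotonicity principle for the volume of asymptotically hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

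\begin{abstract}
Let $(M^{n+1},g)$, $n\geq2$, be a complete manifold which is asymptotic to the hyperbolic space and has scalar curvature $R\geq-n(n+1)$. We prove, in every dimension, that its volume-renormalized mass is non-negative and vanishes only for the hyperbolic space. The infimum of this mass on $M$ is determined by the Yamabe invariant of the compactification of $M$. We deduce a hyperbolic version of the Shi--Tam inequality for all convex reference domains, in which the weights of the earlier versions are replaced by a volume term, and a volume comparison theorem for hyperbolic polyhedra. The proof rests on a monotonicity principle: when the conformal boundary is pushed outwards, the volume-renormalized mass decreases at a rate given by the usual energy.
\end{abstract}

\maketitle

\section{Introduction}

The Positive Mass Theorem (PMT) compares a manifold, under a lower bound on its scalar curvature, with the model space which it approaches at infinity. For Asymptotically Hyperbolic (AH) spin manifolds, Wang \cite{Wa} and Chru\'sciel and Herzlich \cite{CH} proved it by means of imaginary Killing spinors. The spin assumption was later removed \cite{CD,HKLZ}.

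Shi and Tam \cite{ST1} found the counterpart of the Euclidean PMT for compact manifolds. If $\Omega$ has non-negative scalar curvature, and if its boundary $\Sigma$ has mean curvature $H>0$ and is isometric to a strictly convex Euclidean hypersurface with mean curvature $H_0$, then the Brown--York mass $\int_\Sigma(H_0-H)$ is non-negative. The search for a hyperbolic version began with Wang and Yau \cite{WY} and led to the following result of Shi and Tam ($n=2$) and Kwong.

\begin{theorem}\label{STK}\cite{ST2,K}
Let $(\Omega^{n+1},g)$ be a compact spin manifold with $R\geq-n(n+1)$. Assume that its boundary $\Sigma$ has $H>0$ and is isometric to a strictly convex hypersurface of $\Hy\subset\mathbb{R}^{n+1,1}$ enclosing the origin, with position vector ${\bf X}=(x,t)$. Then, for an explicit $\alpha>1$ depending on this hypersurface, the vector $\int_\Sigma(H_0-H)(x,\alpha t)\,d\Sigma$ is future causal or zero.
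\end{theorem}

Hijazi, Montiel and Raulot \cite{HMR} obtained the same conclusion for the vector $\int_\Sigma H^{-1}(H_0^2-H^2){\bf X}\,d\Sigma$, without convexity. In these results either the weight or the Brown--York integrand has to be modified. A weight appears because the proofs measure the scalar curvature against the squared length of an imaginary Killing spinor, which is not constant.

Measuring the scalar curvature against the constant function leads to a problem about {\it volume}. Schoen \cite{Sc} conjectured that, on a closed hyperbolic manifold, no metric with $R\geq-n(n+1)$ has smaller volume than the hyperbolic one. This follows from Perelman's work in dimension three (see \cite{An,AST}), and it holds near the hyperbolic metric in all dimensions \cite{BCG}. In the AH setting, the volume is replaced by the {\it volume-renormalized mass} of Dahl, Kr\"oncke and McCormick \cite{DKM}. For a manifold with $\ell$ ends, on which $g$ approaches the hyperbolic metric $b$, it is defined by
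\begin{equation}\label{mvr}
\mvr(g):=\lim_{r\to\infty}\Big(\int_{\partial M_r}(\dv_bg-d\tr_bg)(\nu)\,dS_b+2n\big(|M_r|_g-\ell\,|B_r|_b\big)\Big).
\end{equation}
Here $M_r$ is the region bounded by the coordinate spheres of radius $r$, $B_r$ is the hyperbolic ball, and $|\cdot|$ denotes volume (see Section \ref{setting}). Using the Ricci flow, they proved:

\begin{theorem}\label{DKM3}\cite{DKM}
Let $g$ be an AH metric on $\mathbb{R}^3$ such that $R+6$ is non-negative and integrable. Then $\mvr(g)\geq0$, with equality only if $g$ is hyperbolic.
\end{theorem}

An earlier volume comparison for three-manifolds with a horizon is due to Brendle and Chodosh \cite{BC}, and a proof of positivity by Green's functions to Kr\"oncke, Oronzio and Pinoy \cite{KOP}. All these arguments are three-dimensional. In higher dimensions positivity was, to our knowledge, available only for metrics close to the hyperbolic one \cite{HJS,DKM} or conformal to it \cite{DKM}.

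In this paper, we settle this question in all dimensions and for every topology, and we find the optimal lower bound. For a closed manifold $N^{n+1}$, let
$$
\cV(N):=\inf\big\{|N|_h\ :\ R_h\geq-n(n+1)\big\}\geq0 .
$$
In terms of the Yamabe invariant $Y(N)$, this number is $0$ if $Y(N)\geq0$ and $\big(|Y(N)|/n(n+1)\big)^{(n+1)/2}$ otherwise. We denote by $\widehat M$ the closed manifold obtained from an AH manifold $M$ by adding one point to each end. Throughout, $n\geq2$ and manifolds are smooth and orientable.

\begin{theorem}\label{AH}
Let $(M^{n+1},g)$ be a complete connected AH manifold of order $\tau>n/2$, with finitely many ends and with scalar curvature $R\geq-n(n+1)$. Then
\begin{equation}\label{AHineq}
\mvr(g)\geq2n\,\cV(\widehat M)\geq0 .
\end{equation}
If the first inequality is an equality, then $(M,g)$ is isometric to $\Hy$. Moreover, $2n\,\cV(\widehat M)$ is the infimum of $\mvr$ over all such metrics on $M$.
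\end{theorem}

When $\tau>n$, the boundary integral in (\ref{mvr}) tends to zero. We obtain the AH analogue of Schoen's conjecture:

\begin{corollary}
If $\tau>n$ in Theorem \ref{AH}, then
$$\lim_{r\to\infty}\big(|M_r|_g-\ell\,|B_r|_b\big)\geq\cV(\widehat M),$$
and the inequality is strict unless $(M,g)$ is the hyperbolic space.
\end{corollary}

Theorem \ref{AH} has a quasi-local version, which answers the problem described at the beginning with no weight and with the Brown--York integrand unchanged. Mean curvatures are traces of second fundamental forms, for the outward normal.

\begin{theorem}\label{QL}
Let $(\Omega^{n+1},g)$ be a compact connected Riemannian manifold with smooth boundary $\Sigma=\Sigma_1\cup\dots\cup\Sigma_\ell$. Assume that:
\begin{enumerate}
\item The scalar curvature satisfies $R\geq-n(n+1)$;
\item Each component $\Sigma_j$ has mean curvature $H>0$ and is isometric to the boundary of a smooth compact convex domain $D_j\subset\Hy$, whose mean curvature is $H_0>0$.
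\end{enumerate}
Let $\widehat\Omega$ be obtained by attaching the balls $\Sp^{n+1}\setminus{\rm int}\,D_j$ to $\Omega$, where $\Hy$ is viewed as a ball in $\Sp^{n+1}$. Then
\begin{equation}\label{QLineq}
\bm(g):=\int_\Sigma(H_0-H)\,d\Sigma+n\Big(|\Omega|_g-\sum_j|D_j|_b\Big)\geq n\,\cV(\widehat\Omega)\geq0 .
\end{equation}
The first inequality is an equality if and only if $\Sigma$ is connected and $(\Omega,g)$ is isometric to $D_1$. Moreover, $n\,\cV(\widehat\Omega)$ is the infimum of $\bm$ over all such metrics on $\Omega$ with the given boundary metric.
\end{theorem}

The quantity $\bm$ involves no choice of origin. For the bound $R\geq-n(n+1)k^2$, scaling multiplies the volume term by $k^2$, so that one formally recovers the Brown--York mass as $k\to0$. The right-hand sides of (\ref{AHineq}) and (\ref{QLineq}) show that these masses detect the topology. For instance, $\cV(N)=\frac{2\pi^2}{9}c_1^2(N)$ for a minimal complex surface $N$ of general type \cite{LeB}.

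Our last result concerns compact manifolds for which only a conformal structure is prescribed near the boundary.

\begin{theorem}\label{poly}
Let $P\subset\Hy$ be a compact convex polyhedron with non-empty interior. Let $(\Omega,g)$ be a compact connected manifold such that a neighborhood of $\partial\Omega$ is conformally diffeomorphic, smoothly up to the boundary, to a neighborhood of $\partial P$ in $P$. If $R\geq-n(n+1)$ and the faces of $\Omega$ have mean curvature $H\geq0$, then
$$|\Omega|_g\geq|P|_b ,$$
with equality if and only if $(\Omega,g)$ is isometric to $P$.
\end{theorem}

In particular, let $\Gamma$ be a cocompact hyperbolic reflection group. Then Schoen's inequality holds, on the closed manifolds defined by the torsion-free subgroups of finite index, for every $\Gamma$-invariant metric which is conformal to $b$ near the mirrors. There is no restriction on the metric inside the chambers. The general conjecture for closed manifolds is not proved here.

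The three theorems follow from a statement about conformal classes (Theorem \ref{principle}). An end which is exactly hyperbolic is conformal to a half cylinder, which can be prolonged. We prolong it by a length $t$, and take the complete conformal metric with $R=-n(n+1)$ on the longer manifold. The derivative in $t$ of its volume-renormalized mass is $-(n-1)$ times its usual energy, hence is non-positive by the PMT. As $t\to\infty$, the manifold degenerates into $\widehat M$, joined to copies of $\Hy$ by small necks. Thus the volume inequality is the integral of a one-parameter family of positive mass inequalities.

The use of a conformal deformation whose derivative is controlled by the PMT goes back to Bray's proof of the Penrose inequality \cite{Br}, where the deformation is a different one. The renormalized action and its behavior within a conformal class come from \cite{DKM}, and the expression of the energy by the Ricci tensor from \cite{He}. The passage to Theorem \ref{QL} follows the quasi-spherical method of \cite{Ba,ST1,WY}. The PMT is used as a known result (Theorem \ref{PMT}), so that for spin manifolds only its spinorial proof is needed.

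\section{Geometric and analytic preliminaries}

This section introduces the renormalized action, the associated conformal variational problem and the energy of an end. We use the notation
$$
\Delta=\tr\nabla^2,\quad a=\frac{4n}{n-1},\quad q=\frac{2(n+1)}{n-1},\quad \rho_g=R_g+n(n+1),\quad E_g=\Ric_g+ng .
$$
For a positive function $u$, the metric $g_u:=u^{4/(n-1)}g$ satisfies
\begin{equation}\label{conf}
dv_{g_u}=u^q\,dv_g,\qquad R_{g_u}=u^{1-q}(-a\Delta u+R_gu).
\end{equation}
We also fix a smooth function $\chi:\mathbb{R}\to[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

\subsection{The geometric setting}\label{setting}

Write $b=dr^2+\sinh^2r\,g_{\Sp}$, where $g_{\Sp}$ is the round metric of $\Sp^n$. A tensor $\eta$ belongs to $C^{k,\alpha}_\tau$ if the $C^{k,\alpha}$-norms of $e^{\tau r}\eta$ on unit balls are bounded.

A complete connected manifold $(M^{n+1},g)$ without boundary is {\it AH of order $\tau$} if, outside a compact set, it consists of ends $\cE_1,\dots,\cE_\ell$, each identified with the exterior of a ball in $\Hy$, on which $\eta:=g-b\in C^{2,\alpha}_\tau$. We always assume that $\tau>n/2$, so that $\rho_g\in L^2\cap L^\infty$. If $\eta$ vanishes for large $r$, we say that $g$ is {\it hyperbolic at infinity}.

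Let $F(r)$ be the boundary integral in (\ref{mvr}). On each end, the linearization of the scalar curvature at $b$ gives
$$
\rho_g\,dv_g-2n(dv_g-dv_b)=\big(\dv_b(\dv_b\eta-d\tr_b\eta)+O(e^{-2\tau r})\big)\,dv_b .
$$
The error term is integrable. Hence the {\it renormalized action}
\begin{equation}\label{action}
\cA(g):=\lim_{r\to\infty}\Big(\int_{M_r}\big(R_g+n(n-1)\big)dv_g+2n\ell\,|B_r|_b-F(r)\Big)
\end{equation}
is finite, and
\begin{equation}\label{mA}
\mvr(g)=\int_M\rho_g\,dv_g-\cA(g)
\end{equation}
whenever $\rho_g$ is integrable or non-negative. In the latter case the value $+\infty$ is allowed. If $\rho_g=0$ and $k$ is a compactly supported symmetric tensor, the first variation of the Einstein--Hilbert action reads
\begin{equation}\label{firstvar}
\frac{d}{d\eps}\Big|_{\eps=0}\cA(g+\eps k)=-\int_M\<E_g,k\>\,dv_g .
\end{equation}
In this case $E_g$ is trace-free and divergence-free.

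\subsection{A conformal variational problem}

For $u\geq0$, set
$$
W(u):=n(n-1)(u^q-1)-n(n+1)(u^2-1).
$$
Then $W(1)=0$ and $W'(u)=2n(n+1)u(u^{q-2}-1)$. It follows that $W(u)\geq c_n(u-1)^2$ for some $c_n>0$. On the set of bounded functions $u\geq0$ with $u-1\in H^1(M)$, we consider
$$
J_g(u):=\int_M\big(a|du|^2+\rho_g(u^2-1)+W(u)\big)\,dv_g .
$$
If $u$ is smooth and positive and $u-1\in C^{2,\alpha}_\tau$, then
\begin{equation}\label{AJ}
\cA(g_u)=\cA(g)+J_g(u).
\end{equation}
Indeed, integrating (\ref{conf}) over $M_r$ produces the boundary term $-a\int u\,\partial_\nu u$, while $F(r)$ changes by $-a\int\partial_\nu u$. These cancel in (\ref{action}) up to $O(e^{(n-2\tau)r})$. We define
$$
\mu(g):=-\cA(g)-\inf J_g .
$$

\begin{lemma}\label{min}
Let $g$ be AH with $\rho_g\geq-\Lambda$, where $\Lambda\geq0$, and define $L\geq1$ by $L^{q-2}=1+\Lambda/n(n+1)$. Then $J_g$ has a smooth minimizer $u$, with $0<u\leq L$, $\rho_{g_u}=0$ and
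\begin{equation}\label{minest}
\|u-1\|^2_{H^1}+|J_g(u)|\leq C(n,\Lambda)\,\|\rho_g\|_{L^2}^2 .
\end{equation}
If $\rho_g$ is integrable, then
\begin{equation}\label{mum}
\mvr(g)-\mu(g)=\int_M\big(a|du|^2+\rho_gu^2+W(u)\big)dv_g\geq-L^2\int_M(\rho_g)_-\,dv_g .
\end{equation}
If $g$ is hyperbolic at infinity, then $u-1$ and all its derivatives are $O(e^{-nr})$.
\end{lemma}

\pf
The function $u\mapsto\rho_gu^2+W(u)$ is non-decreasing on $[L,\infty)$. So replacing $u$ by $\min(u,L)$ does not increase $J_g$. For $0\leq u\leq L$ we have
$$|\rho_g(u^2-1)|\leq\frac{c_n}2(u-1)^2+C\rho_g^2,$$
hence $J_g(u)\geq c\|u-1\|_{H^1}^2-C\|\rho_g\|^2_{L^2}$. Since $J_g(1)=0$, the direct method gives a minimizer which satisfies (\ref{minest}). If $W$ is extended as an even function, then $J_g(|u|)=J_g(u)$, so the sign constraint plays no role, and
$$
a\Delta u=\rho_gu+n(n+1)(u^{q-1}-u).
$$
By the strong maximum principle and elliptic regularity, $u$ is positive and smooth, and (\ref{conf}) gives $\rho_{g_u}=0$. Formula (\ref{mum}) follows from (\ref{mA}) and $u\leq L$.

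Suppose that $g$ is hyperbolic at infinity and let $v=u-1$. For large $r$ we have $\Delta v=cv$, where $c$ is a bounded positive function. As $v\in L^2$, local estimates show that $v\to0$. Since $\Delta e^{-nr}=n^2(1-\coth r)e^{-nr}\leq0$, the maximum principle gives $|v|\leq Ce^{-nr}$. Schauder estimates give the same bound for the derivatives.
\qed

\subsection{The energy of an end}

Let $V$ be a linear combination of the components of the position vector of $\Hy\subset\mathbb{R}^{n+1,1}$. If $\rho_g=0$ and $\tau>(n+1)/2$, the energy-momentum of the end $\cE_j$ is defined by
$$
\bp_j(g;V):=\lim_{r\to\infty}\int_{S_r}\Big(V(\dv_b\eta-d\tr_b\eta)+(\tr_b\eta)\,dV-\eta(\nabla V,\cdot)\Big)(\nu)\,dS_b ,
$$
where $S_r$ is the coordinate sphere in $\cE_j$. The {\it energy} is $\bp_j(g):=\bp_j(g;\cosh r)$. We use the PMT in the following form.

\begin{theorem}\label{PMT}
Let $(M^{n+1},g)$ be AH of order $\tau>(n+1)/2$, with one end and with $R=-n(n+1)$. Then its energy is non-negative. If its energy-momentum vanishes, then $(M,g)$ is isometric to $\Hy$.
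\end{theorem}

For spin manifolds this is proved in \cite{Wa,CH}. For the inequality in general, see \cite{CD}, together with the density theorem of \cite{DS}, and \cite{HKLZ} for all dimensions. The equality case is deduced from the inequality in \cite{HJM}.

The next lemma contains the two facts about the energy which we need. Formula (\ref{flux}) is a special case of \cite{He}, and we derive it because its sign is essential.

\begin{lemma}\label{energy}
Let $g$ be hyperbolic at infinity, let $u$ be given by Lemma \ref{min} and let $\widehat g=g_u$. Then, on each end, $\bp_j(\widehat g)\geq0$ and
\begin{equation}\label{flux}
\lim_{r\to\infty}\int_{S_r}E_{\widehat g}(\sinh r\,\partial_r,\widehat\nu)\,dS_{\widehat g}=-\frac{n-1}{2}\,\bp_j(\widehat g).
\end{equation}
\end{lemma}

\pf
The metric $\widehat g$ is AH of order $n>(n+1)/2$. Let $v=u-1$. We have $\widehat g-b=\frac4{n-1}vb+O(e^{-2nr})$, so that
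\begin{equation}\label{wr}
\bp_j(\widehat g)=a\lim_{r\to\infty}\int_{S_r}(v\sinh r-\partial_rv\,\cosh r)\,dS_b .
\end{equation}
Up to errors $O(e^{-2nr})$, we have $\Delta v=(n+1)v$ and $E_{\widehat g}=-2(\nabla^2v-vb)$. These errors do not contribute to the limit in (\ref{flux}). Integrating the equation for $v$ over $S_r$ gives
$$
\int_{S_r}(\partial_r^2v-v)\,dS_b=n\int_{S_r}(v-\coth r\,\partial_rv)\,dS_b+O(e^{-nr}).
$$
The left-hand side of (\ref{flux}) is therefore $-\frac{2n}a\bp_j(\widehat g)$, as claimed.

If $\ell=1$, the energy is non-negative by Theorem \ref{PMT}. Otherwise, let $M'$ be obtained by adding a point to each end other than $\cE_j$. The conformal class of $g$ extends smoothly to $M'$. Choose in this class a metric $g'$ which equals $b$ far out in $\cE_j$, and let $\widehat g'=g'_{u'}$ be given by Lemma \ref{min}. Its energy is non-negative by Theorem \ref{PMT}.

On $M$, write $\widehat g'=\widehat g_w$. Then $w$ tends to $1$ in $\cE_j$ and to $0$ in the other ends, and $a\Delta_{\widehat g}w=n(n+1)(w^{q-1}-w)$. By the maximum principle $w\leq1$, so that $u'\leq u$ far out in $\cE_j$. Let $\phi(r)\geq0$ be the mean value of $u-u'$ on $S_r$. By (\ref{wr}),
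$$
\bp_j(\widehat g)-\bp_j(\widehat g')=-a\,|\Sp^n|\lim_{r\to\infty}\sinh^nr\,\cosh^2r\,\Big(\frac{\phi}{\cosh r}\Big)'.
$$
If this number were negative, then $\phi/\cosh r$ would eventually be strictly increasing. This is impossible, since this function is non-negative and tends to zero.
\qed

\section{The monotonicity principle}

We now prove the result on which the rest of the paper depends. It contains no curvature assumption.

\begin{theorem}\label{principle}
Every AH manifold $(M^{n+1},g)$ of order $\tau>n/2$ satisfies
\begin{equation}\label{main}
\mu(g)\geq2n\,\cV(\widehat M).
\end{equation}
\end{theorem}

Assume first that $g$ is hyperbolic at infinity. On each end we use the coordinate $s=\log\tanh(r/2)<0$, in which
$$
b=\sinh^{-2}(s)\,(ds^2+g_{\Sp}),\qquad\partial_s=\sinh r\,\partial_r .
$$
Choose $\delta>0$ so that $g=b$ on the regions $\{-\delta\leq s<0\}$. Extend $s$ to a smooth function on $M$, with $s<-\delta$ outside these regions. The metric $\overline g:=\sinh^2(s)\,g$ is cylindrical for $s\geq-\delta$. It therefore extends to the manifold $M^\infty$ obtained by attaching $[0,\infty)\times\Sp^n$ to each end, and its conformal class extends to $\widehat M$, which is $M^\infty$ with one point added to each end. For $t\geq0$, we set
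$$
M^t:=\{s<t\}\subset M^\infty,\qquad g_t:=\sinh^{-2}(t-s)\,\overline g .
$$
Then $(M^0,g_0)=(M,g)$. Each $(M^t,g_t)$ is hyperbolic at infinity, with $s-t$ in place of $s$.

\begin{proposition}\label{mono}
The function $f(t):=\mu(g_t)$ is non-increasing on $[0,\infty)$.
\end{proposition}

\pf
Let $Z=\zeta(s)\partial_s$, where $\zeta$ is smooth, vanishes for $s\leq-\delta$ and equals $1$ for $s\geq-\delta/2$. The flow $\Phi_t$ of $Z$ maps $M$ diffeomorphically onto $M^t$. The metrics $h_t:=\Phi_t^*g_t$ form a smooth family on $M$, they are equal to $b$ outside the compact set $K=\{s\leq-\delta/2\}$, and $f(t)=\mu(h_t)$. Since the $g_t$ are all conformal to $\overline g$, there are smooth functions $\lambda_t$ such that
\begin{equation}\label{hdot}
\partial_th_t=\mathcal{L}_Zh_t+\lambda_th_t .
\end{equation}

Fix $T>0$ and $t_0\in[0,T]$. Let $u$ be the minimizer of $J_{h_{t_0}}$ and let $\widehat g=(h_{t_0})_u$. Keeping $u$ fixed, we consider
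$$
\varphi(t):=-\cA(h_t)-J_{h_t}(u)=-\cA\big((h_t)_u\big).
$$
Then $\varphi\leq f$ and $\varphi(t_0)=f(t_0)$. Up to a constant, $-\varphi(t)$ equals
$$
\int_K\big(a|du|^2_{h_t}+R_{h_t}u^2+n(n-1)u^q\big)\,dv_{h_t}.
$$
By Lemma \ref{min}, $u$ is bounded in $L^\infty(K)\cap H^1(K)$ independently of $t_0\in[0,T]$. Hence $|\varphi''|\leq C$ on $[0,T]$, with $C$ independent of $t_0$.

By (\ref{hdot}), the derivative of $(h_t)_u$ at $t_0$ is a compactly supported tensor of the form $\mathcal{L}_Z\widehat g+\lambda\widehat g$. Since $E_{\widehat g}$ is trace-free and divergence-free, (\ref{firstvar}) and Lemma \ref{energy} give
\begin{align*}
\varphi'(t_0)=\int_M\<E_{\widehat g},\mathcal{L}_Z\widehat g\>\,dv_{\widehat g}
&=2\lim_{r\to\infty}\int_{\partial M_r}E_{\widehat g}(Z,\widehat\nu)\,dS_{\widehat g}\\
&=-(n-1)\sum_{j=1}^\ell\bp_j(\widehat g)\leq0 .
\end{align*}
It follows that
$$f(t)\geq f(t_0)-C(t_0-t)^2\qquad\text{for all }0\leq t\leq t_0\leq T .$$
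We sum this inequality over the subdivision of an interval $[t_1,t_2]\subset[0,T]$ into $N$ equal parts. Letting $N\to\infty$ gives $f(t_1)\geq f(t_2)$.
\qed

\begin{proposition}\label{limit}
We have $\liminf_{t\to\infty}f(t)\geq2n\,\cV(\widehat M)$.
\end{proposition}

\pf
Let $\eps>0$. We claim that the conformal class induced on $\widehat M$ contains a metric $h$ such that
\begin{equation}\label{closed}
\int_{\widehat M}\big(R_h+n(n-1)\big)\,dv_h\leq-2n\,\cV(\widehat M)+\eps .
\end{equation}
If the first eigenvalue of the conformal Laplacian is negative, the class contains a metric with $R_h=-n(n+1)$. For this metric the integral is $-2n|\widehat M|_h\leq-2n\cV(\widehat M)$. Otherwise the class contains a metric with $R\geq0$. Shrinking it shows that $\cV(\widehat M)=0$ and makes the integral arbitrarily small. This proves the claim.

On $M^\infty$, write $h=\overline g_\phi$. Since $h$ is smooth at the added points, $\phi$ and its derivatives with respect to $\overline g$ are $O(e^{-(n-1)s/2})$. Likewise $g_t=\overline g_{\psi}$, with $\psi=\sinh^{-(n-1)/2}(t-s)$. On $M^t$, for large $t$, we define
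$$
U:=\chi(s-t/2)\,\phi+\big(1-\chi(s-t/2)\big)\,\psi,\qquad g':=\overline g_U .
$$
The metric $g'$ is conformal to $g_t$ and coincides with it for $s\geq t/2+1$. By (\ref{AJ}), $f(t)\geq-\cA(g')$. Let $B$ be the ball of $\Hy$ on which the coordinate $\log\tanh(r/2)$ is less than $1-t/2$. By (\ref{action}),
$$
\cA(g')=\int_{\{s<t/2+1\}}\big(-aU\Delta_{\overline g}U+R_{\overline g}U^2+n(n-1)U^q\big)\,dv_{\overline g}+2n\ell\,|B|_b .
$$
As $t\to\infty$, the volume of $B$ tends to zero. On $\{t/2\leq s\leq t/2+1\}$, the function $U$ and its derivatives are $O(e^{-(n-1)t/4})$, so this region does not contribute to the limit. On $\{s<t/2\}$ we have $g'=h$. Therefore $\cA(g')$ converges to the left-hand side of (\ref{closed}).
\qed

\noindent{\textit{Proof of {\bf Theorem \ref{principle}}:}}
If $g$ is hyperbolic at infinity, the result follows from Propositions \ref{mono} and \ref{limit}. In general, let $g^i$ be equal to $g$ on $M_i$ and to $b+\chi(r-i)\eta$ on the ends. These metrics are hyperbolic at infinity and converge uniformly to $g$. Moreover, $\rho_{g^i}=O(e^{-\tau r})$ uniformly in $i$, so that $\rho_{g^i}\to\rho_g$ in $L^2$. The estimate preceding (\ref{action}) is also uniform in $i$, which gives $\cA(g^i)\to\cA(g)$.

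By Lemma \ref{min}, the minimizers $u_i$ of $J_{g^i}$ are uniformly bounded, and $u_i-1$ is bounded in $H^1$. Hence $J_g(u_i)-J_{g^i}(u_i)\to0$, and
$$
\mu(g)\geq\limsup_{i\to\infty}\big(-\cA(g)-J_g(u_i)\big)=\limsup_{i\to\infty}\mu(g^i)\geq2n\,\cV(\widehat M).
$$
\qed

\begin{remark}
{\rm The expander entropy of \cite{DKM} is $\cA(g)$ plus the infimum of
$$
\int_M\big(4|du|^2+\rho_g(u^2-1)+2n(1-u^2+u^2\log u^2)\big)\,dv_g .
$$
Since $u^{q-2}\geq1+\frac2{n-1}\log u^2$ and $a>4$, this integral is at most $J_g(u)$. By Theorem \ref{principle}, the entropy of every AH metric is at most $-2n\cV(\widehat M)$. In particular, the hyperbolic metric is a global maximizer.}
\end{remark}

\section{The volume-renormalized mass}

In this section we prove Theorems \ref{AH} and \ref{poly}. The statement on the infimum is postponed to Section \ref{opt}.

\subsection{Einstein manifolds}

The equality case requires the following rigidity property. Such results are well known under stronger decay assumptions, and we reduce to them by the usual change of gauge (see \cite{CDLS}).

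\begin{lemma}\label{einstein}
An AH manifold of order $\tau>n/2$ with $\Ric=-ng$ is isometric to $\Hy$.
\end{lemma}

\pf
If $n=2$, then $M$ is a quotient of $\mathbb{H}^3$. Each end of $M$ is simply connected, so its preimage consists of $|\pi_1(M)|$ disjoint unbounded regions with compact boundary. Since $\mathbb{H}^3$ has only one end, $M$ is simply connected.

Let $n\geq3$ and let $\Delta_L$ be the Lichnerowicz Laplacian. Recall from \cite{Lee} that, on $\Hy$ and for $0<\theta<n$, the operators $\nabla^*\nabla+n$ on vector fields and $\Delta_L+2n$ on symmetric tensors are isomorphisms from $C^{k+2,\alpha}_\theta$ onto $C^{k,\alpha}_\theta$.

Fix an end and a number $\tau_0$ with $n/2<\tau_0<\min(\tau,n)$. For large $i$, the metric $\widetilde g=b+(1-\chi(r-i))\eta$ on $\Hy$ is close to $b$ in $C^{2,\alpha}_{\tau_0}$. The implicit function theorem gives a small vector field $X\in C^{3,\alpha}_{\tau_0}$ such that $\Psi=\exp X$ is a harmonic diffeomorphism from $\widetilde g$ to $b$. Let $\eta'=\Psi_*\widetilde g-b\in C^{2,\alpha}_{\tau_0}$. In this gauge, the Einstein equation expresses $(\Delta_L+2n)\eta'$, outside a compact set, by terms which are at least quadratic in $\eta'$ and its first two derivatives. These terms belong to $C^{0,\alpha}_{2\tau_0}$, and $2\tau_0>n$. Hence $\eta'\in C^{2,\alpha}_\theta$ for every $\theta<n$.

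After this change of charts, $M$ is AH of some order $\theta>(n+1)/2\geq2$. Large coordinate spheres have mean curvature $n\coth r+O(e^{-\theta r})>n$. A compact connected manifold with $\Ric\geq-ng$ whose boundary has $H>n$ has connected boundary, by the second variation of a shortest geodesic between two components \cite{Ka}. So $M$ has one end. By \cite{He}, $\bp_1(g;V)$ is a constant multiple of $\lim\int_{S_r}E_g(\nabla V,\nu)$, hence it vanishes for every $V$. We conclude by Theorem \ref{PMT}.
\qed

\subsection{Non-negativity and rigidity}

Let $g$ be as in Theorem \ref{AH}. If $\rho_g$ is not integrable, then $\mvr(g)=+\infty$ by (\ref{mA}). Otherwise, (\ref{mum}) and Theorem \ref{principle} give
$$
\mvr(g)\geq\mu(g)\geq2n\,\cV(\widehat M),
$$
which is (\ref{AHineq}).

Suppose that equality holds. Then the integral in (\ref{mum}) vanishes, so that $u=1$ and $\rho_g=0$. Let $k$ be a compactly supported symmetric tensor. We have $\|\rho_{g+\eps k}\|_{L^2}=O(\eps)$. By (\ref{main}), (\ref{minest}) and (\ref{firstvar}),
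\begin{align*}
2n\,\cV(\widehat M)\leq\mu(g+\eps k)&=-\cA(g+\eps k)+O(\eps^2)\\
&=2n\,\cV(\widehat M)+\eps\int_M\<E_g,k\>\,dv_g+O(\eps^2).
\end{align*}
Since $\eps$ may have either sign, $E_g=0$. By Lemma \ref{einstein}, $(M,g)$ is the hyperbolic space.
\qed

\subsection{Hyperbolic polyhedra}

We now prove Theorem \ref{poly}. Choose a smooth positive function $\phi$ on $\Omega$ such that $g':=g_\phi$ coincides with $b$ near the boundary. Attaching $\Hy\setminus P$, we obtain a smooth manifold $(M,g')$ which is hyperbolic at infinity, with
$$
\cA(g')=\int_\Omega\big(R_{g'}+n(n-1)\big)\,dv_{g'}+2n|P|_b .
$$
Let $u$ be the minimizer of $J_{g'}$ and let $y=\phi u$ on $\Omega$. The faces are totally geodesic for $g'$. By (\ref{conf}) and the divergence theorem, we get
$$
\int_\Omega\big(a|du|_{g'}^2+R_{g'}u^2\big)\,dv_{g'}=\int_\Omega\big(a|dy|_g^2+R_gy^2\big)\,dv_g+2\int_{\partial\Omega}Hy^2\,dS_g .
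$$
Since $n(n-1)y^q-n(n+1)y^2=W(y)-2n$, this yields
\begin{align*}
2n\big(|\Omega|_g-|P|_b\big)=\mu(g')&+\int_\Omega\big(a|dy|^2+\rho_gy^2+W(y)\big)\,dv_g+2\int_{\partial\Omega}Hy^2\,dS_g\\
&+\int_{\Hy\setminus P}\big(a|du|^2+W(u)\big)\,dv_b .
\end{align*}
All the terms on the right are non-negative, the first one by Theorem \ref{principle}. This proves the inequality.

If equality holds, then $y=1$ on $\Omega$ and $u=1$ outside. The smooth metric $g'_u$ is then equal to $g$ on $\Omega$ and to $b$ on $\Hy\setminus P$. It has $R=-n(n+1)$ and $\mvr=0$, so it is the hyperbolic space by Theorem \ref{AH}. An isometric embedding of $\Hy\setminus P$ into $\Hy$ is the restriction of a global isometry. Hence $\Omega$ is isometric to $P$. The converse is clear.
\qed

\section{A quasi-local mass with a volume term}

This last section is devoted to Theorem \ref{QL} and to the optimality of our bounds. We write $D$ for the disjoint union of the domains $D_j$, and $\cE$ for the disjoint union of their exteriors.

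\subsection{The quasi-spherical extension}

By convexity, $\cE=[0,\infty)\times\Sigma$ and $b=dt^2+\gamma_t$, where $t$ is now the distance to $D$. If $\kappa_i\geq0$ are the principal curvatures of $\partial D$, those of $\Sigma_t=\{t\}\times\Sigma$ are
$$\frac{\kappa_i+\tanh t}{1+\kappa_i\tanh t}.$$
They are positive for $t>0$ and tend to $1$. Let $H_0$ be their sum and $\sigma_2$ their second elementary symmetric function. For a positive function $w$, the metric $g^w=w^2dt^2+\gamma_t$ gives $\Sigma_t$ the mean curvature $H_0/w$, and
\begin{equation}\label{rhow}
\rho_{g^w}=\frac{2}{w^3}\Big(H_0\,\partial_tw-w^2\Delta_{\gamma_t}w-(\sigma_2+n)(w-w^3)\Big).
\end{equation}
The existence statement below is that of \cite{WY,K}. The identity is the unweighted form of the monotonicity formula used in \cite{ST2}.

\begin{proposition}\label{qs}
There is a smooth positive function $w$ on $\cE$ such that $\rho_{g^w}=0$ and $w=H_0/H$ on $\Sigma$. The functions $w-1$, $\partial_tw$ and $\Delta_{\gamma_t}w$ are $O(e^{-(n+1/2)t})$, and
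\begin{equation}\label{qsid}
\int_\Sigma(H_0-H)\,d\Sigma=\int_{\cE}\sigma_2\frac{(w-1)^2}{w}\,dv_b+n\int_{\cE}(w-1)\,dv_b .
\end{equation}
\end{proposition}

\pf
The equation $\rho_{g^w}=0$ is parabolic, because $H_0>0$. At a spatial maximum of $w$, the function $y=1-w^{-2}$ satisfies $\partial_ty\leq-2\beta y$, where $\beta=(\sigma_2+n)/H_0>0$. At a spatial minimum the opposite inequality holds. Hence $w$ stays between two positive constants. Since $\beta\to(n+1)/2$ uniformly, we also get $w-1=O(e^{-(n+1/2)t})$. The metrics $\gamma_t$ have uniformly bounded geometry. The Krylov--Safonov and Schauder estimates therefore give existence for all $t$, and the same decay for the derivatives.

We have $\partial_t(H_0\,d\Sigma_t)=(2\sigma_2+n)\,d\Sigma_t$. Together with (\ref{rhow}), this gives
$$
\frac d{dt}\int_{\Sigma_t}\frac{H_0}{w}\,d\Sigma_t=\int_{\Sigma_t}\Big(\frac{\sigma_2}{w}+(\sigma_2+n)w\Big)\,d\Sigma_t ,
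$$
and consequently
$$
\frac d{dt}\int_{\Sigma_t}\Big(H_0-\frac{H_0}{w}\Big)\,d\Sigma_t=-\int_{\Sigma_t}\Big(\sigma_2\frac{(w-1)^2}{w}+n(w-1)\Big)\,d\Sigma_t .
$$
The area of $\Sigma_t$ is $O(e^{nt})$, so the integral on the left tends to zero. Integrating over $[0,\infty)$ gives (\ref{qsid}).
\qed

\subsection{Non-negativity of the quasi-local mass}

For $T\geq1$, let $w_T=1+\chi(t-T)(w-1)$. On $M=\Omega\cup\cE$, consider the metric equal to $g$ on $\Omega$ and to $g^{w_T}$ on $\cE$. It is hyperbolic at infinity, and $\widehat M=\widehat\Omega$. By (\ref{rhow}) and Proposition \ref{qs}, the function $\rho_{g^{w_T}}$ is supported in $\{T\leq t\leq T+1\}$, is bounded independently of $T$, and has $L^1$-norm $O(e^{-T/2})$.

Along $\Sigma$, the induced metrics and the mean curvatures of the two sides agree. By Miao's smoothing \cite[Proposition 3.1]{Mi}, there are smooth metrics $g_{T,\delta}$ which differ from the glued metric only in the $\delta$-neighborhood of $\Sigma$, converge to it uniformly as $\delta\to0$, and have uniformly bounded scalar curvature. Theorem \ref{principle} and (\ref{mum}) give
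$$
2n\,\cV(\widehat\Omega)\leq\mu(g_{T,\delta})\leq\mvr(g_{T,\delta})+C\big(\delta+e^{-T/2}\big).
$$
For these metrics, $\mvr$ reduces to its volume term. Letting $\delta\to0$ and $T\to\infty$, we obtain
$$
\cV(\widehat\Omega)\leq|\Omega|_g-|D|_b+\int_{\cE}(w-1)\,dv_b .
$$
By (\ref{qsid}), this means that
\begin{equation}\label{QLdef}
\bm(g)\geq n\,\cV(\widehat\Omega)+\int_{\cE}\sigma_2\frac{(w-1)^2}{w}\,dv_b ,
\end{equation}
which proves (\ref{QLineq}).

\subsection{The equality case}

Assume that $\bm(g)=n\cV(\widehat\Omega)$. Then $g$ minimizes $\bm$ among the metrics on $\Omega$ which have the same boundary metric, $\rho\geq0$ and $H>0$. Since $\sigma_2>0$ for $t>0$, (\ref{QLdef}) gives $w=1$. Hence $H=H_0$.

We first show that $g$ is Einstein. Minimizing $J_g$ on $\Omega$ among the functions equal to $1$ on $\Sigma$ gives, as in Lemma \ref{min}, a function $0<u\leq1$ with $\rho_{g_u}=0$. The metric $g_u$ has mean curvature $H+\frac a2\partial_\nu u\geq H$, and its volume is smaller than that of $g$ unless $u=1$. By minimality $u=1$, so that $\rho_g=0$.

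Let $k$ be a symmetric tensor with compact support in the interior of $\Omega$. The Dirichlet problem for $-\Delta+n+1$ is uniquely solvable. By the implicit function theorem, there is a smooth family $g^\eps=(g+\eps k)_{u_\eps}$ with $u_0=1$, $u_\eps=1$ on $\Sigma$ and $\rho_{g^\eps}=0$. For small $\eps$ its mean curvature is positive. Moreover,
$$
2\,\bm(g^\eps)={\rm const}-\int_\Omega\big(R_{g^\eps}+n(n-1)\big)\,dv_{g^\eps}-2\int_\Sigma H_{g^\eps}\,d\Sigma .
$$
The boundary metric is fixed, so the first variation of this action has no boundary term. The conformal part of the variation does not contribute, since $E_g$ is trace-free. The derivative at $\eps=0$ is therefore $\int_\Omega\<E_g,k\>\,dv_g$. It must vanish for every $k$, and so $E_g=0$.

Next, let $A$ and $A_0$ be the second fundamental forms of $\Sigma$ in $\Omega$ and in $D$, and let $B=A-A_0$. Both manifolds are Einstein with the same constant, and $H=H_0$. The Gauss and Codazzi equations then give
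$$
|A|=|A_0|,\qquad\tr B=0,\qquad\dv_\Sigma B=0 .
$$
In particular $2\<B,A_0\>=-|B|^2$. On $D_j$, let $V$ be the hyperbolic cosine of the distance to an interior point. Then $\nabla^2_\Sigma V=V\gamma_0-(\partial_\nu V)A_0$ on $\Sigma_j$, and $\partial_\nu V>0$ by convexity. Hence
$$
0=\int_\Sigma\<B,\nabla^2_\Sigma V\>\,d\Sigma=\frac12\int_\Sigma(\partial_\nu V)\,|B|^2\,d\Sigma ,
$$
and $A=A_0$.

In Gaussian coordinates, the Einstein equation determines all normal derivatives of the metric along $\Sigma$ from the first two fundamental forms. So $g$ and $b$ define a smooth Einstein metric on $\Omega\cup\cE$, which is hyperbolic at infinity. By Lemma \ref{einstein}, this manifold is $\Hy$. It has only one end, so $\Sigma$ is connected. As in the proof of Theorem \ref{poly}, $\Omega$ is isometric to $D_1$. Conversely, if $\Omega$ is isometric to $D_1$, the boundary identification does not affect $\int_\Sigma H_0\,d\Sigma$, so $\bm(g)=0$ and equality holds throughout (\ref{QLineq}).
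\qed

\subsection{Optimality of the lower bounds}\label{opt}

It remains to compute the infima in Theorems \ref{AH} and \ref{QL}. By (\ref{conf}) and the convexity of $u\mapsto u^{q-1}$, the metric $b_u$ with $u=1+\eps v>0$ satisfies
\begin{equation}\label{strict}
\rho_{b_u}\geq a\,\eps\,u^{1-q}\big(-\Delta v+(n+1)v\big).
\end{equation}
On $\Hy$, we take $v=(\cosh r)^{-(n+1)}$, for which
$$-\Delta v+(n+1)v=(n+1)(n+2)(\cosh r)^{-(n+3)}>0 .$$
This gives AH metrics with $\rho>0$ and $\mvr=O(\eps)$. On $D_j$, we take the solution of $-\Delta v+(n+1)v=1$ which vanishes on the boundary. This gives metrics with $\rho>0$, the same boundary metric, positive mean curvature and $\bm=O(\eps)$.

Let $N=\widehat M$ or $N=\widehat\Omega$. After a slight dilation of an almost minimizing metric, $N$ carries a metric with $\rho>0$ and volume less than $\cV(N)+\eps$. Now $M$ is the connected sum of $\widehat M$ with $\ell$ copies of $\Hy$, and $\Omega$ is the connected sum of $\widehat\Omega$ with the domains $D_j$. The Gromov--Lawson connected sum preserves the strict inequality $\rho>0$, leaves the metrics unchanged outside small balls, and changes the total volume arbitrarily little (see \cite{GL,PY}). The resulting metrics satisfy, respectively,
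$$
\mvr\leq2n\,\cV(\widehat M)+O(\eps)\qquad\text{and}\qquad\bm\leq n\,\cV(\widehat\Omega)+O(\eps).
$$
This completes the proofs of Theorems \ref{AH} and \ref{QL}.
\qed

\end{document}
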